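\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\O{\mathcal{O}}
\def\e{\varepsilon}
\def\si{\sigma}
\def\d{\partial}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\tn}[1]{{|\!|\!|#1|\!|\!|}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up for defocusing NLS on the line]{Blow-up for defocusing
nonlinear Schr\"odinger equations on the line with limit-periodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation on the line in
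the modulation space $M^{\infty,1}$, where the cubic equation has
recently been shown to be globally well-posed. For every odd power
$p\ge 7$, we construct arbitrarily small limit-periodic data whose
solution blows up in finite time. The singularity appears at all the
points of the line at once, and the solution cannot be continued in the
sense of distributions. The proof iterates an amplification mechanism,
based on geometric optics and on a phase locking property. The quintic
case is left open.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

This paper is concerned with the defocusing equation, for
$(t,x)\in\R_+\times\R$:
\begin{equation}\label{eq:nls}
 i\d_t u+\d_x^2u=|u|^{2\si}u\quad;\quad u_{\mid t=0}=u_0,
\end{equation}
where $\si$ is a positive integer, and $u_0$ is bounded but does not
decay. If $u_0$ is in $H^1(\R)$, or is periodic and locally $H^1$, then
the conservations of mass and energy yield a global solution. If $u_0$
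is almost periodic, mass and energy make sense only as mean values, and
they control no local norm. We ask whether the solution is nevertheless
global. For the KdV equation, this question is a part of a conjecture of
P.~Deift \cite{Deift}; for \eqref{eq:nls}, see \cite{OhLP,DSS}.

\begin{defin}
Fix an even function $0\le\varphi\in C_c^\infty(]-1,1[)$ such that
$\sum_{k\in\Z}\varphi(\cdot-k)=1$, and set $\Box_k=\varphi(-i\d_x-k)$.
The modulation space $M=M^{\infty,1}(\R)$ is defined by the norm
\[
 \|f\|_M=\sum_{k\in\Z}\|\Box_kf\|_{L^\infty}.
\]
We denote by $M_{\rm lp}$ the closure in $M$ of the set of smooth
periodic functions.
\end{defin}

The space $M$ is an algebra of bounded continuous functions, on which
the free group $e^{it\d_x^2}$ acts continuously. Therefore
\eqref{eq:nls} is locally well-posed in $M$ for every $\si$
\cite{BGOR,BO}. The elements of $M_{\rm lp}$ are limit-periodic, hence
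almost periodic in the sense of Bohr.

In the integrable case $\si=1$, F.~Klaus \cite{Klaus} has proved that
\eqref{eq:nls} is globally well-posed in $M$. See also S.~Kotani,
Y.~Wang, J.~Xu and S.~Zhang \cite{KWXZ}, who treat both signs of the
cubic nonlinearity for smoother data. For general $\si$, T.~Oh proved
local well-posedness for almost periodic data with summable Fourier
coefficients \cite{OhAP}, and global existence for limit-periodic data
which are exponentially well approximated by periodic functions in the
uniformly local $H^1$ norm \cite{OhLP}. To our knowledge, no blow-up in
$M$ was known for \eqref{eq:nls}. We show that the theorem of
\cite{Klaus} fails for every $L^2$-supercritical odd power, even for
small limit-periodic data.

\begin{theo}\label{theo:main}
Let $\si\ge3$ be an integer, and let $\eta>0$. There exist
$u_0\in M_{\rm lp}$ with $\|u_0\|_M\le\eta$, and $0<T_*<\infty$, such
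that:\\
$1.$ The problem \eqref{eq:nls} has a unique solution
$u\in C([0,T_*[;M)$, and $u(t)\in M_{\rm lp}$ for $0\le t<T_*$.\\
$2.$ For every non-empty open interval $E\subset\R$,
\begin{equation}\label{eq:blow}
 \int_0^{T_*}\!\!\int_E|u(t,x)|^{2\si-2}\,dx\,dt=+\infty .
\end{equation}
\end{theo}

A few comments are in order. By \eqref{eq:blow}, $u$ is unbounded near
$(T_*,x)$ for \emph{every} $x\in\R$, and $|u|^{2\si}u$ is not integrable
there. So $u$ cannot be continued as a distributional solution across
any part of the line $t=T_*$. On the other hand, $u_0$ is the limit in
$M$ of smooth periodic functions, each of which generates a global
solution.

The known singular solutions of defocusing equations with smooth
decaying data \cite{MRRS,BCGS} concern energy-supercritical problems,
while \eqref{eq:nls} is energy-subcritical. The phenomenon also differs
from the dispersive blow-up of \cite{BonaSaut}, which is a linear
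effect: here, $e^{it\d_x^2}u_0$ is bounded on bounded time intervals.

The mechanism is the following. A small wave crosses a periodic solution
at a very high speed, so it only feels mean values of that solution. If
we modulate the periodic solution slowly in space, these mean values act
on the fast wave like coupling constants which depend on time. We choose
the modulation so that a part of the fast wave is concentrated on a
sparse set, where it reaches an arbitrarily large height in a prescribed
time. The resulting solution has much larger mean values, and serves to
amplify a second wave, smaller and faster, in a shorter time. And so on.

Several ingredients are classical. We justify geometric optics in the
Wiener algebra, as in \cite{JMR,CDS}. It is well known in physics that
modulating the coupling constant creates pairs of waves \cite{SLV}.
Keeping a nonlinear oscillator in resonance by changing the frequency of
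such a modulation is called parametric autoresonance \cite{KM}, and the
use of the Hamiltonian as a Lyapunov function is standard in that
context \cite{Kalyakin,Sultanov}. We prove below the versions that we
need.

In Section~\ref{sec:local}, we reduce Theorem~\ref{theo:main} to one
amplification step. Section~\ref{sec:formal} contains the formal
computations, which lead to a system of profile equations. This system
is justified and solved in Section~\ref{sec:rigorous}. In
Section~\ref{sec:stab}, we construct the amplified wave, prove its
stability, and conclude. Some open questions are listed in
Section~\ref{sec:open}.

\smallskip
\noindent{\bf Notation.} From now on, $\si\ge3$. We write
$\T=\R/2\pi\Z$, and $\av{\cdot}_y$ for the mean value with respect to a
periodic variable $y$.

\section{Local theory and reduction}\label{sec:local}

\subsection{The modulation space}
For a family of bounded functions $(u_\kappa)$, set
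\[
 \tn{u}=\sum_{k\in\Z}\sup_\kappa\|\Box_ku_\kappa\|_{L^\infty}
 \ge\sup_\kappa\|u_\kappa\|_M\ge\sup_\kappa\|u_\kappa\|_{L^\infty}.
\]
We have, for $|t|\le1$ and $k\in\Z$,
\begin{equation}\label{eq:M}
\begin{gathered}
 \tn{uv}\le C\tn{u}\,\tn{v}\quad;\quad
 \|\Box_ke^{it\d_x^2}f\|_{L^\infty}\le C\|\Box_kf\|_{L^\infty}\ ;\\
 \|\Box_kf\|_{L^\infty}\le C(1+k^2)^{-1}\|f\|_{W^{2,\infty}}.
\end{gathered}
\end{equation}
The first estimate holds because $\Box_k(\Box_if\,\Box_jg)=0$ for
$|k-i-j|>3$. The second one is reduced to $k=0$ by Galilean invariance,
and the third one follows by integration by parts. Duhamel's formula
then yields local existence and uniqueness in $C([0,T];M)$. It also
shows that among the solutions which obey a given bound in this space,
the solution is a Lipschitz function of its initial value.

Let $S(t)$, $t\in\R$, be the flow of \eqref{eq:nls} on periodic
functions. By the conservation laws and the embedding
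$H^1\subset L^\infty$, it is globally defined and smooth on $H^k$ for
every $k\ge1$.

\begin{defin}
A \emph{path} is a family $v=(v_\chi)_{0\le\chi\le1}$, smooth in
$(\chi,x)$, of functions having a common period $2\pi\ell$,
$\ell\in\N^*$. With $b$ denoting a complex constant, we set
\begin{align*}
 d(v)&=\sum_k\sup_{\chi}\|\Box_k(v_\chi-v_0)\|_{L^\infty},\\
 \Lambda(v)&=\sup\big\{\|S(t)(v_0+b)\|_{L^\infty}\ ;\
 |b|\le1,\ 0\le t\le1\big\},\\
 B_\e(v,T)&=\sum_k\sup\big\{\|\Box_kS(t)(v_\chi+b)\|_{L^\infty}\ ;\
 0\le\chi\le1,\ |b|\le\e,\ 0\le t\le T\big\}.
\end{align*}
\end{defin}
These quantities are finite, by \eqref{eq:M}.

\begin{lem}\label{lem:B}
For every $K>0$, there exist $\e_K,C_K>0$ such that if $T\le1$,
$B_0(v,T)\le K$ and $\e\le\e_K$, then $B_\e(v,T)\le B_0(v,T)+C_K\e$.
\end{lem}
\begin{proof}
Let $y(t)=\tn{S(t')(v_\chi+b)-S(t')v_\chi}$, the parameters being
$\chi$, $|b|\le\e$ and $t'\in[0,t]$. This function is continuous, and
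\eqref{eq:M} gives $y(t)\le\e+C\int_0^t(K+y)^{2\si}y$. We conclude by
Gronwall's lemma and a continuity argument.
\end{proof}

\subsection{The amplification step}
The function $v_0$ should be viewed as a background, and $v_1-v_0$ as a
small wave which becomes very high before time $T$.

\begin{prop}\label{prop:step}
Let $\e,\tau\in]0,1]$ and $\Lambda\ge1$. There exists
$G=G(\e,\tau,\Lambda)$ with the following property. Let
$0\le T\le1-3\tau$, and let $v$ be a path such that
\begin{equation}\label{eq:hyp}
 \Lambda(v)\le\Lambda\quad;\quad
 \av{|S(t)v_1|^{2\si-2}}_x\ge G\ \text{ for }T\le t\le T+\tau.
\end{equation}
Then there exists $\Lambda'\ge1$ such that for every $R\ge1$, one can
find a path $v'$ with:
\begin{enumerate}
\item $\Lambda(v')\le\Lambda'$, $d(v')\le10\e$ and
 $\|v'_0-v_0\|_M\le d(v)+2\e$.
\item $B_0(v',T')\le B_\e(v,T')+10\e$ for all $T'\in[0,T]$.
\item $|S(t)v'_1-S(t)v_1|\le\e$ for $0\le t\le T$ and $|x|\le R$.
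\item $\av{|S(t)v'_1|^{2\si-2}}_x\ge R$ for $T+3\tau\le t\le1$.
\item $\int_T^{T+3\tau}\!\int_E|S(t)v'_1|^{2\si-2}dx\,dt\ge R$ for every
 interval $E\subset[-R,R]$ of length at least $1/R$.
\end{enumerate}
\end{prop}

It is essential that $\Lambda'$ does not depend on $R$.

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $T_n=1-2^{-n}$ and $\tau_n=2^{-n}/6$, so that
$T_{n+1}=T_n+3\tau_n$. We construct $\e_n\le2^{-n}$, $\Lambda_n$, and
paths $v^n$ which satisfy \eqref{eq:hyp} with the parameters
$(\e_n,\tau_n,\Lambda_n,T_n)$. We start with $\e_0=\Lambda_0=1$ and
$v^0_\chi=\chi A$, where $A$ is a large constant.

Given $v^n$, let $\Lambda_{n+1}$ be the number $\Lambda'$ of
Proposition~\ref{prop:step}. Let $K=B_{\e_n}(v^n,T_n)+10$, and choose
$\e_{n+1}\le\min(2^{-n-1},\e_K)$ such that $C_K\e_{n+1}\le2^{-n}$. Then
let $v^{n+1}$ be the path given by Proposition~\ref{prop:step} with
\[
 R=R_n=\max\big(n+1,G(\e_{n+1},\tau_{n+1},\Lambda_{n+1})\big).
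\]
By (1) and (4), the induction can go on.

By (1), $v_1^n$ converges in $M$ to some $u_0\in M_{\rm lp}$. By (2) and
Lemma~\ref{lem:B},
\[
 B_{\e_{n+1}}(v^{n+1},T_m)\le B_{\e_n}(v^n,T_m)+11\cdot2^{-n}
 \quad\text{for }n\ge m.
\]
Thus for each $m$, the sequence $u^n(t)=S(t)v_1^n$ is bounded in
$C([0,T_m];M)$, hence convergent in that space. Its limit
$u\in C([0,1[;M)$ solves \eqref{eq:nls}, with values in $M_{\rm lp}$. By
(3), $|u-u^{n+1}|\le1$ on $[0,T_{n+1}]\times[-n,n]$. Since
$R_n\to\infty$, (5) yields \eqref{eq:blow} with $T_*=1$.

Finally, $r^{1/\si}u(r^2t,rx)$ is also a solution. For $0<r\le1$, the
spectrum of $(\Box_ku_0)(r\,\cdot)$ lies in an interval of length $2$,
so $\|u_0(r\,\cdot)\|_M\le C\|u_0\|_M$. Taking $r$ small, we obtain
arbitrarily small data.
\end{proof}

\section{Formal computations}\label{sec:formal}

The identities of this section are exact. Their relation to
\eqref{eq:nls} is established in Section~\ref{sec:rigorous}.

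\subsection{Phases and resonances}
Let $\lambda$ be a large integer, and $X_0\in\R$. Set
\[
 N=\lambda^{10},\quad q=\frac{\lambda^6-\lambda^2}{2N},\quad y=x-2Nt.
\]
On the torus $\mathcal T=(\R/2\pi\ell\Z)\times\T^6$, with variables
$(x,X,\theta,z,\alpha,\beta,\gamma)$, consider
\[
 \Theta_\lambda(t,x)=\Big(x,\ X_0+\frac{x}{2N},\ qx,\ \lambda^{-2}y,\
 \lambda y,\ \lambda^3y,\ Nx-(N^2+\lambda^2)t\Big).
\]
For a Fourier index $n=(n_x,n_X,\dots,n_\gamma)\in\ell^{-1}\Z\times\Z^6$,
we have $n\cdot\Theta_\lambda=n_XX_0+\xi x-\Omega t$, with
\begin{gather*}
 \xi=n_\gamma N+\xi_1+\xi_2\quad;\quad
 \Omega=n_\gamma(N^2+\lambda^2)+2N\xi_1\ ;\\
 \xi_1=n_\beta\lambda^3+n_\alpha\lambda+n_z\lambda^{-2}\quad;\quad
 \xi_2=n_x+n_\theta q+\frac{n_X}{2N}.
\end{gather*}
Let $D_\lambda$ be the Fourier multiplier with symbol $\xi^2-\Omega$.
Then $U(t,\Theta_\lambda(t,x))$ solves \eqref{eq:nls} as soon as
\begin{equation}\label{eq:lift}
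 i\d_tU-D_\lambda U=|U|^{2\si}U\quad\text{on }\mathcal T.
\end{equation}

\begin{lem}\label{lem:res}
As $\lambda\to\infty$, $D_\lambda(n)$ has a finite limit $D(n)$ in the
following three cases, and $|D_\lambda(n)|\to\infty$ otherwise:
\begin{itemize}
\item $n_\gamma=n_z=n_\alpha=n_\beta=0$; then $D(n)=n_x^2$.
\item $n_\gamma=1$, $n_\alpha=\pm1$, $n_x=n_\beta=n_\theta=0$; then
 $D(n)=n_X$.
\item $n_\gamma=1$, $n_\beta=\pm1$, $n_\theta=-1$,
 $n_x=n_\alpha=n_z=0$; then $D(n)=n_X$.
\end{itemize}
\end{lem}
\begin{proof}
If $n_\gamma\notin\{0,1\}$, then
$D_\lambda\sim(n_\gamma^2-n_\gamma)N^2$. If $n_\gamma=0$, then
$D_\lambda=(\xi_1+\xi_2)^2-2N\xi_1$. The first term is $\O(\lambda^6)$,
and $|2N\xi_1|\ge\lambda^8$ for large $\lambda$, unless
$n_z=n_\alpha=n_\beta=0$. If $n_\gamma=1$, then
\[
 D_\lambda=2N\xi_2+(\xi_1+\xi_2)^2-\lambda^2=2Nn_x+\O(\lambda^6).
\]
When moreover $n_x=0$, we have $\xi_2=\O(\lambda^{-4})$, and
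\[
 D_\lambda=(n_\beta^2+n_\theta)\lambda^6+2n_\alpha n_\beta\lambda^4
 +(n_\alpha^2-1-n_\theta)\lambda^2+2n_\beta n_z\lambda+n_X
 +\O(\lambda^{-1}).
\]
The first four coefficients vanish if and only if $n_\theta=-n_\beta^2$,
$n_\alpha^2+n_\beta^2=1$ and $n_\beta n_z=0$.
\end{proof}

\subsection{The profile equations}
Let $\Pi$ be the projection on the modes listed in Lemma~\ref{lem:res}.
The expected limit of \eqref{eq:lift} is
\begin{equation}\label{eq:limit}
 U=\Pi U\quad;\quad i\d_tU-DU=\Pi\big(|U|^{2\si}U\big).
\end{equation}
Let $\Phi\in C^\infty(\T;\R)$ and $\omega=\Phi'$. We seek a solution of
the form
\begin{equation}\label{eq:ansatz}
\begin{aligned}
 U={}&w\big(t,X,\theta+\Phi(X),x\big)\\
 &+e^{i\gamma}\Big(2a(t,X,z)\cos\alpha
 +2c(t,X)e^{-i(\theta+\Phi(X))}\cos\beta\Big).
\end{aligned}
\end{equation}
Introduce the \emph{moments} $m_j=\av{|w|^{2j}}_x$, and
\[
 P_l(a,c,\theta)=
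 \av{\big|2a\cos\alpha+2ce^{-i\theta}\cos\beta\big|^{2l}}_{\alpha,\beta}
 \quad;\quad e_l=\frac1{\si+1}\binom{\si+1}{l}^2 .
\]
For $w,V\in\C$,
\[
 \frac1{\si+1}\av{|w+e^{i\gamma}V|^{2\si+2}}_\gamma
 =\sum_{l=0}^{\si+1}e_l|w|^{2(\si+1-l)}|V|^{2l}.
\]
The derivatives of this expression with respect to $\bar w$ and $\bar V$
are the coefficients of $1$ and $e^{i\gamma}$ in the nonlinearity. Since
$U$ is even in $\alpha$ and in $\beta$, we find that \eqref{eq:limit} is
equivalent to
\begin{gather}
 i\d_tw+\d_x^2w=|w|^{2\si}w+\sum_{l=1}^{\si}(\si+1-l)e_l\av{P_l}_z
 |w|^{2\si-2l}w,\label{eq:w}\\
 i(\d_t+\d_X)a=\d_{\bar a}W\quad;\quad
 i(\d_t+\d_X)c=\av{\d_{\bar c}W}_z-\omega c,\label{eq:ac}
\end{gather}
where
\begin{equation}\label{eq:W}
 W=\frac12\sum_{l=1}^{\si+1}e_l\av{m_{\si+1-l}\,P_l(a,c,\cdot)}_\theta.
\end{equation}

Set $I=|a|^2$, $J=|c|^2$ and $\delta=\arg c-\arg a$. Then $P_l$ is the
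mean value of
\[
 \Big(4I\cos^2\alpha+4J\cos^2\beta
 +8\sqrt{IJ}\cos\alpha\cos\beta\cos(\delta-\theta)\Big)^l .
\]
Only the even powers of the last term contribute, so
\begin{equation}\label{eq:P}
 P_l=\sum_{0\le2j\le l}(IJ)^jp_{l,j}(I,J)\cos2j(\delta-\theta).
\end{equation}
Here $p_{l,j}$ is a homogeneous polynomial of degree $l-2j$, with
non-negative coefficients, and its coefficient of $I^{l-2j}$ is
positive. Note that $W$ does not depend on $\delta$ if the moments do
not depend on $\theta$.

\subsection{A system with one degree of freedom}
We follow \eqref{eq:ac} along a line $t-X=\text{const.}$, with a dot
denoting $d/dX$, and we regard the moments as given functions of
$(X,\theta)$. Let $Z\subset\T$ be an arc of length $2\pi f$, and assume
that $a=\e\mathbf 1_Z(z)$ and $c=\e$ at $X=-1$. Then $a$ remains zero
outside $Z$, and independent of $z$ in $Z$. Let $I$ and $\delta$ denote
the values taken in $Z$. The quantity $fI+J$ is conserved, hence
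\[
 J=J(I)=\e^2+f(\e^2-I).
\]
The arguments of $a$ and $c$ have derivatives $-\d_IW$ and
$\omega-\av{\d_JW}_z$, and $\dot I=-\d_\delta W$. Therefore, as long as
$J>0$,
\begin{equation}\label{eq:red}
 \dot I=-\d_\delta H,\quad\dot\delta=\omega+\d_IH\quad;\quad
 (I,\delta)_{\mid X=-1}=(\e^2,0),
\end{equation}
where
\begin{equation}\label{eq:H}
 H(X,I,\delta)=W\big(I,J(I),\delta\big)
 -(1-f)\int_0^I(\d_JW)\big(0,J(I')\big)dI'.
\end{equation}
This system also makes sense for $f=0$.

We can now explain the role of the assumptions. Suppose that $f=0$.
Since $\omega$ is at our disposal, we may prescribe $\delta$. For a
suitable choice, the terms $l=2$ and $l=\si$ in \eqref{eq:W} give
roughly
\[
 \dot I\approx\e^2\av{m_{\si-1}\cos2\theta}_\theta I
 +\e^2\av{m_1\cos2\theta}_\theta I^{\si-1}.
\]
If $m_{\si-1}$ is large, the first term quickly makes $I$ large. Since
$\si\ge3$, the second term then sends $I$ to infinity within a short
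distance. For small $f>0$, the new moment $fI^{\si-1}$ can be made
large, while the mass $fI$ taken from $c$ remains small.

\section{Rigorous results on the profiles}\label{sec:rigorous}

\subsection{Justification of the limit}
For a function $U$ on $[0,T]\times\mathcal T$, we write
$U^{[\lambda]}(t,x)=U(t,\Theta_\lambda(t,x))$. All the wave numbers are
rational, so $U^{[\lambda]}$ is periodic in $x$, with a period in
$2\pi\N^*$ which depends only on $\lambda$ and $\ell$. In the next
statement, $U$ may depend smoothly on a parameter $\kappa$ in a compact
interval or disc. The suprema in $\tn{\cdot}$ are taken over all the
variables except $x$.

\begin{prop}\label{prop:wkb}
Let $U$ be smooth, of the form \eqref{eq:ansatz}. As
$\lambda\to\infty$:\\
$1.$ If $U$ solves \eqref{eq:limit} on $[0,T]$, then
$\tn{S(t)U^{[\lambda]}(0)-U^{[\lambda]}(t)}\to0$.\\
$2.$ We have
$\tn{U^{[\lambda]}}\le\tn{w}+2\sup|a|+2\sup|c|+o(1)$. The same holds on
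$[0,T']$, uniformly in $T'\le T$.\\
$3.$ For any smooth function $F$ on $[0,T]\times\mathcal T$,
$\av{F^{[\lambda]}(t)}_x\to\av{F(t)}_{\mathcal T}$ uniformly in $t$.
Moreover, for any bounded rectangle $Q\subset[0,T]\times\R$,
\[
 \iint_QF^{[\lambda]}dx\,dt\to
 \iint_Q\av{F(t,x,X_0,0,\cdot)}_{z,\alpha,\beta,\gamma}dx\,dt.
\]
\end{prop}
\begin{proof}
$1.$ We use the algebra norm
$\|U\|_t=\sum_n\sup_{t'\le t,\,\kappa}|\widehat U(t',n)|$, which
dominates $\tn{U^{[\lambda]}}$ on $[0,t]$. Let $F(U)=|U|^{2\si}U$, and
\[
 r_\lambda(t)=e^{-itD_\lambda}U(0)
 -i\int_0^te^{-i(t-t')D_\lambda}F(U(t'))dt'-U(t).
\]
Each Fourier coefficient of $r_\lambda$ goes to zero uniformly in
$(t,\kappa)$. For the modes of Lemma~\ref{lem:res}, this follows from
\eqref{eq:limit}. For the other modes, $\widehat U(n)=0$, and the
integral is $\O(1/|D_\lambda(n)|)$ by integration by parts. By dominated
convergence, $\|r_\lambda\|_T\to0$.

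Picard iteration in the above norm solves \eqref{eq:lift} locally in
time, with the initial value $U(0)$. As long as the solution $U_\lambda$
satisfies $\|U_\lambda-U\|_t\le1$,
\[
 \|U_\lambda-U\|_t\le\|r_\lambda\|_T+C\int_0^t\|U_\lambda-U\|_{t'}dt',
\]
with $C$ independent of $\lambda$. So $U_\lambda$ exists on $[0,T]$ for
large $\lambda$, and $\|U_\lambda-U\|_T\to0$. By uniqueness in
$C([0,T];M)$, $U_\lambda^{[\lambda]}(t)=S(t)U^{[\lambda]}(0)$.

$2.$ The operator $\Box_k$ multiplies the mode $n$ by $\varphi(\xi-k)$.
Let $\xi^0=n_\gamma N+n_\beta\lambda^3+n_\alpha\lambda+n_x$. For fixed
$n$,
\[
 \sum_k|\varphi(\xi-k)-\varphi(\xi^0-k)|\le\min(2,C|\xi-\xi^0|)\to0 .
\]
Since $\|U\|_T<\infty$, we may replace $\xi$ with $\xi^0$, up to an
error $o(1)$. The new multiplier acts on $w$ as $\Box_k$ in the variable
$x$. It multiplies each of the four terms in $e^{i(\gamma\pm\alpha)}$,
$e^{i(\gamma\pm\beta)}$ by a non-negative number, and for each term the
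sum over $k$ of these numbers is $1$.

$3.$ It is enough to consider a single mode. If $n\ne0$, then $\xi\ne0$
for large $\lambda$. If $(n_z,n_\alpha,n_\beta,n_\gamma)\ne0$, then
$|\Omega|\to\infty$. Otherwise, $\Omega=0$ and $\xi\to n_x$.
\end{proof}

\subsection{Construction of the profiles}
We use the variables $(s,X)$, where $s=t-X$. Then $\d_t$ becomes $\d_s$,
and $\d_t+\d_X$ becomes $\d_X$. Let $w_0(X,\theta,x)$ be smooth, and let
$0<s_0<1/2$. Fix a smooth function $0\le\psi\le1$, zero near $X=-1$ and
equal to $1$ for $X\ge-1/2$. For $0\le s\le s_0$ and $-1\le X\le1$,
consider
\begin{equation}\label{eq:goursat}
\left\{
\begin{aligned}
 &i\d_sw+\d_x^2w=|w|^{2\si}w
 +\psi(X)\sum_{l=1}^{\si}(\si+1-l)e_l\av{P_l}_z|w|^{2\si-2l}w,\\
 &i\d_Xa=\d_{\bar a}W\quad;\quad i\d_Xc=\av{\d_{\bar c}W}_z-\omega c,\\
 &w_{\mid s=0}=S(X)w_0(X,\theta)\quad;\quad
 (a,c)_{\mid X=-1}=\big(a^{\rm in}(s,z),c^{\rm in}(s)\big).
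\end{aligned}
\right.
\end{equation}
The incoming data $(a^{\rm in},c^{\rm in})$ belong to
$C([0,s_0];L^\infty(\T)\times\C)$. Note that $m_1$ does not depend on
$s$, and that $\av{|a|^2}_z+|c|^2$ does not depend on $X$. Let
\[
 \mathcal X=C^1\big([-1,1]\times\T;H^3(\R/2\pi\ell\Z)\big).
\]

\begin{lem}\label{lem:goursat}
$1.$ The problem \eqref{eq:goursat} has a unique local solution in $s$,
with $w$ continuous in $\mathcal X$ and $a$ bounded. It extends to
$[0,s_0]$ provided that $\sup_{X,\theta}\|w\|_{H^3}$ and $\sup|a|$ remain
bounded.\\
$2.$ Assume that the solution exists on $[0,s_0]$. Consider a uniformly
bounded sequence of incoming data, converging to
$(a^{\rm in},c^{\rm in})$ in $L^1([0,s_0]\times\T)$. For large $n$, the
corresponding solutions exist on $[0,s_0]$, the functions $a_n$ are
uniformly bounded, and $\int_0^{s_0}\sup_X\av{|a_n-a|}_zds\to0$.\\
$3.$ Assume that the solution exists on $[0,s_0]$, and that the incoming
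data are smooth, with compact support in $0<s<s_0$. Then it defines a
smooth solution of \eqref{eq:w}--\eqref{eq:ac} for $0\le t\le1$ and
$X\in\T$, which is smooth with respect to parameters. Representing $\T$
by $[-\pi,\pi]$, we have $w=S(t)w_0$ and $a=c=0$ for $X\notin[-1,t]$.\\
The same holds with $-1\le X\le T$ and $0\le t\le T$, for any
$T\in[0,1]$.
\end{lem}
\begin{proof}
Fix $s$ and $w\in\mathcal X$. The second line of \eqref{eq:goursat} is
an ordinary differential equation in $L^\infty(\T)\times\C$, whose
coefficients are $C^1$ in $X$. We check that its solution is bounded in
terms of $\|w\|_{\mathcal X}$, $\omega$ and the size of the data. First,
$c$ is bounded, by the conservation law. Next, all the terms in
\eqref{eq:W} are non-negative, and the last one gives
$W\ge C^{-1}|a|^{2\si+2}$. Since the system is Hamiltonian,
\[
 \frac d{dX}\big(\av W_z-\omega|c|^2\big)=\av{\d_XW}_z-\omega'|c|^2
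 \le C\big(1+\av W_z\big).
\]
Thus $\av W_z$ is bounded, and so is $\d_Xc$. Then for each $z$,
\[
 \frac{dW}{dX}=\d_XW+2\operatorname{Re}(\d_cW\,\d_Xc)\le C(1+W),
\]
so $a$ is bounded.

The vector field being polynomial, Gronwall's lemma shows that on
bounded sets, $\sup_X(\av{|a-\tilde a|}_z+|c-\tilde c|)$ is controlled by
\[
 \|w-\tilde w\|_{\mathcal X}+\av{|a^{\rm in}-\tilde a^{\rm in}|}_z
 +|c^{\rm in}-\tilde c^{\rm in}|.
\]
By the equations for $\d_Xa$ and $\d_Xc$, the same quantity controls the
difference of the coefficients $\av{P_l}_z$ in $C^1([-1,1]\times\T)$.
The first line of \eqref{eq:goursat} is therefore a semilinear evolution
equation in the algebra $\mathcal X$, whose nonlinearity is Lipschitz on
bounded sets. Local existence and the second point follow, by Picard
iteration and Gronwall's lemma.

If $\|w\|_{H^3}$ and $a$ are bounded, then $\av{P_l}_z$ is bounded in
$C^1$. So $\d_Xw$ and $\d_\theta w$ solve linear equations with
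coefficients and sources bounded in $H^3$. This gives the continuation
criterion. For smooth data, the higher derivatives are estimated by
induction in the same way.

For the last point, extend $(a,c)$ by zero for $s\notin[0,s_0]$, and
extend $w$ by the flow $S$. If $t\ge0$ and $(a,c)\ne0$, then
$X\ge-s_0$, so $\psi(X)=1$: the equations \eqref{eq:w}--\eqref{eq:ac}
hold. Finally, for $0\le t\le1$ and $X$ close to $\pm1$, we have
$w=S(t)w_0$ and $a=c=0$. We use these formulas on the rest of the
circle.
\end{proof}

\section{Amplification and its stability}\label{sec:stab}

We turn to the proof of Proposition~\ref{prop:step}. Let $2\pi\ell$ be
the period of $v$, and let $X_0=T+5\tau/2$.

\subsection{The background and the reference trajectory}
For $i=1,2,3$, let $L_i$ be the closed middle half of the interval
$]T+(i-1)\tau,T+i\tau[$. Let $0\le\zeta_i\le1$ be smooth, compactly
supported in that open interval, and equal to $1$ on $L_i$. Let
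$0\le\chi_0\le1$ be an even smooth function on $\T$, supported in
$|\theta|\le1/\si$ and equal to $1$ for $|\theta|\le1/(2\si)$. Choose
$\iota\in\C$ with $|\iota|=1$ and
$\operatorname{Re}(\bar\iota\av{v_0}_x)=0$. For $X\in[-\pi,\pi]$, set
\begin{equation}\label{eq:w0}
 w_0(X,\theta)=v_{\zeta_1(X)\chi_0(\theta)+\zeta_3(X)}
 +\e\,\iota\,\zeta_2(X)\chi_0(\theta).
\end{equation}
The two stages of the amplification take place in $L_1$ and $L_2$. In
$L_3$, which contains $X_0$, the background is $v_1$.

The moments at $s=0$ are
$m_j^0(X,\theta)=\av{|S(X)w_0(X,\theta)|^{2j}}_x$. They are even in
$\theta$. Let $H_f$ be the function \eqref{eq:H} associated with these
moments. By \eqref{eq:P}, $g=-\d_\delta H_0$ is given by
\begin{equation}\label{eq:g}
 g(X,I,\delta)=\sum_{2\le2j\le l\le\si}j\,e_l\,(\e^2I)^j
 p_{l,j}(I,\e^2)\av{m^0_{\si+1-l}\cos2j\theta}_\theta\sin2j\delta .
\end{equation}
For $X\in L_2$, the conservation of mass yields
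$m_1^0=\av{|v_0|^2}_x+\e^2\chi_0^2$, and we have $m_j^0\le\Lambda^{2j}$.
Isolating the term $(j,l)=(1,\si)$, we get, for $X\in L_2$, $I\ge1$ and
$\delta\ge0$,
\begin{equation}\label{eq:g2}
 \big|g-2\mu I^{\si-1}\sin2\delta\big|\le C(\Lambda)\,\delta\,I^{\si-2}.
\end{equation}
Here $\mu=c_0\e^4$, where $c_0>0$ depends only on $\si$ and $\chi_0$.
Set $\delta_\infty=3\pi/8$.

\begin{lem}\label{lem:ref}
There exists $G(\e,\tau,\Lambda)$ such that under the assumption
\eqref{eq:hyp}, the following holds. There exist $X_1<X_\infty$ in the
interior of $L_2$, and $\omega\in C^\infty([-1,X_\infty[;\R)$, such that
the solution $(I_*,\delta_*)$ of \eqref{eq:red} with $H=H_0$ exists on
$[-1,X_\infty[$. The function $I_*$ is non-decreasing, goes to $+\infty$
as $X\to X_\infty$, and
\[
 \delta_*=\delta_\infty,\quad\dot I_*\ge\mu I_*^{\si-1}
 \quad\text{on }[X_1,X_\infty[.
\]
\end{lem}
\begin{proof}
We prescribe $\delta_*$ as a smooth function of $(X,I_*)$, solve
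$\dot I_*=g(X,I_*,\delta_*)$, and then define
$\omega=\dot\delta_*-\d_IH_0(X,I_*,\delta_*)$. Note that $I_*$ is
constant on any interval where $\delta_*=0$.

By \eqref{eq:g2}, there exists $\rho_1=\rho_1(\e,\tau,\Lambda)\ge1$,
with $\mu\rho_1\tau\ge8$, such that for $X\in L_2$ and $I\ge\rho_1$,
\begin{equation}\label{eq:rho1}
 g\ge0\ \text{ if }0\le\delta\le\delta_\infty\quad;\quad
 g\ge\mu I^{\si-1}\ \text{ if }\delta=\delta_\infty.
\end{equation}

Let $X\in L_1$, $1\le i\le\si-1$ and $2\le2j\le\si$. Outside the support
of $\chi_0$, $m_i^0$ is equal to
$\av{|S(X)v_0|^{2i}}_x\le\Lambda^{2\si}$, which does not depend on
$\theta$. On this support, $\cos2j\theta\ge1/2$. Subtracting that
constant from $m_i^0$, and using \eqref{eq:hyp} where $\chi_0=1$, we
find
\[
 \av{m_i^0\cos2j\theta}_\theta\ge-\Lambda^{2\si}\quad;\quad
 \av{m_{\si-1}^0\cos2\theta}_\theta\ge\frac G{4\pi\si}-\Lambda^{2\si}.
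\]
For $0\le\delta\le1/\si$, we have $j\delta\le\sin2j\delta\le2j\delta$.
So if in addition $I\le2\rho_1$, \eqref{eq:g} gives
\[
 g\ge\delta\,I\,\e^2\big(c_1G-C(\Lambda,\rho_1)\big),
 \qquad c_1=c_1(\si)>0.
\]
We fix $G$ so large that this implies
$g\ge4\si\tau^{-1}\log(\rho_1/\e^2)\,\delta I$.

For $X\le\min L_2$, we take $\delta_*=\si^{-1}\eta_1(X)\eta_2(I_*)$,
with smooth functions $0\le\eta_i\le1$. The function $\eta_1$ is
supported in $L_1$ and equals $1$ on an interval of length $\tau/4$. The
function $\eta_2$ equals $1$ for $I\le\rho_1$, and $0$ for
$I\ge2\rho_1$. Then $I_*$ is non-decreasing, and
$\rho_1\le I_*\le2\rho_1$ at $X=\min L_2$.

Next, we let $\delta_*$ increase from $0$ to $\delta_\infty$ on an
interval $[\min L_2,X_1]$ of length at most $\tau/8$, short enough for
$I_*$ to remain finite. Afterwards we keep $\delta_*=\delta_\infty$. By
\eqref{eq:rho1}, $\dot I_*\ge\mu I_*^{\si-1}\ge\mu I_*^2$, so $I_*$
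blows up at some $X_\infty\le X_1+1/(\mu\rho_1)\le X_1+\tau/8$.
\end{proof}

\subsection{Phase locking}
Let $R\ge1$, and $\Gamma=2^{\si+3}R^2$. For a large parameter $\rho$,
define $X_\rho$ by $I_*(X_\rho)=\rho$, and set
\begin{equation}\label{eq:param}
 f=\Gamma\rho^{-3/2},\quad s_0=\rho^{5/2-\si},\quad\text{so that}\quad
 s_0f\rho^{\si-1}=\Gamma.
\end{equation}
As $\rho\to\infty$, we have $f\rho\to0$ and, since $\si\ge3$,
$s_0\log^2\rho\to0$.

We stop the amplification at the height $\rho$. In \eqref{eq:w0}, we
multiply $\zeta_2$ by a smooth function with values in $[0,1]$, equal to
$1$ for $X\le X_\rho$ and to $0$ for $X\ge X_\rho+\rho^{1-\si}$. We keep
the notations $w_0$, $m_j^0$ and $H_f$. We also choose
$\Phi\in C^\infty(\T;\R)$ with $\Phi'=\omega$ on $[-1,X_\rho]$, and from
now on $\omega$ stands for $\Phi'$.

The functions $S(X)w_0(X,\theta)$, $|X|\le1$, remain in a bounded subset
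of $H^3$ which does not depend on $\rho$. Below, the constants may depend
on $v$, $\e$, $\tau$ and $R$, but not on $\rho$.

\begin{lem}\label{lem:lock}
For $\rho$ large enough, the following holds. Let the moments in
\eqref{eq:H} be continuous functions of $(X,\theta)$ such that
\begin{equation}\label{eq:close}
 m_1=m_1^0\quad;\quad|m_j-m_j^0|\le s_0\log\rho\quad(2\le j\le\si).
\end{equation}
Then the solution of \eqref{eq:red} satisfies $I\le2\rho$ on $[-1,1]$,
and $I\ge\rho/2$ on $[X_\rho,1]$.
\end{lem}
\begin{proof}
As long as $I\le2\rho$, we have $\e^2/2\le J\le2$. By \eqref{eq:W} and
\eqref{eq:P}, the terms of $W$ which involve $m_j$, $j\ge2$, have degree
at most $\si-1$ in $(I,J)$, and those which depend on $\delta$ are
divisible by $J$. Hence
\begin{equation}\label{eq:pert}
 |\d_I(H-H_f)|+|\d_\delta(H-H_f)|\le Cs_0(\log\rho)(1+I)^{\si-2}.
\end{equation}

\emph{A Lyapunov function.} For $X_1\le X\le X_\rho$, we can write
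\[
 H_f=h_0I^{\si+1}+(h_1+h_2J)I^\si
 +\big(\mu\e^{-2}J\cos2\delta+h_3\big)I^{\si-1}
 +\sum_{l=0}^{\si-2}k_lI^l,
\]
with $J=J(I)$. Here $h_0>0$, $h_1$ and $h_2$ are constants, because
$m_1^0$ does not depend on $X$. The functions $h_3(X,J)$ and
$k_l(X,\delta,J,f)$ are polynomials in $(J,f)$. Their coefficients do
not depend on $\rho$, and are smooth up to $X=X_\infty$. The integral in
\eqref{eq:H} has been included in $k_1I$.

Let $Y=I-I_*$, and
\[
 K=I_*^{1-\si}\Big(H_f(X,I_*+Y,\delta)-H_f(X,I_*,\delta_\infty)
 +\omega Y+\dot I_*\,(\delta-\delta_\infty)\Big).
\]
Then \eqref{eq:red} reads
\begin{equation}\label{eq:YK}
 \dot Y=-I_*^{\si-1}\d_\delta K-\d_\delta(H-H_f)\quad;\quad
 \dot\delta=I_*^{\si-1}\d_YK+\d_I(H-H_f).
\end{equation}
Set $r_1=1/I_*$ and $r_2=fI_*$, so that $f=r_1r_2$ and
$J=\e^2-r_2+r_1r_2(\e^2-Y)$. We expand $K$, recalling that
$\omega=-\d_IH_0$ and $\dot I_*=-\d_\delta H_0$ at the point
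$(X,I_*,\delta_\infty)$. The first two terms of $H_f$ contribute
respectively
\[
 h_0\binom{\si+1}2Y^2+\O(r_1)\quad\text{and}\quad
 \si h_2(J-\e^2)Y-h_2r_2Y+\O(r_1),
\]
and the other terms contain no positive power of $I_*$. Thus $K$ is a
polynomial in $(r_1,r_2)$, whose coefficients are smooth functions of
$(X,Y,\delta)$, independent of $\rho$. Its constant term is
\[
 K_0(Y,\delta)=h_0\binom{\si+1}2Y^2+\mu\Big(\cos2\delta
 -\cos2\delta_\infty+2(\delta-\delta_\infty)\sin2\delta_\infty\Big).
\]
Since $\cos2\delta_\infty<0$, $K_0$ has a strict local minimum, equal to
zero, at $(0,\delta_\infty)$. Fix a closed disc $\mathcal D$ centered at
this point, of radius at most $1$, such that $K_0\ge\nu>0$ on its
boundary.

As long as $(Y,\delta)\in\mathcal D$, we have $|K-K_0|\le C(r_1+r_2)$.
Moreover, by \eqref{eq:YK}, \eqref{eq:pert} and
$\dot I_*\ge\mu I_*^{\si-1}$,
\[
 \Big|\frac{dK}{dX}\Big|\le C\big(r_1+r_2+|\dot r_1|+|\dot r_2|\big)
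 +Cs_0(\log\rho)\frac{\dot I_*}{I_*}.
\]
The functions $r_1$ and $r_2$ are monotone. So if
$I_*(X_1)\le\rho_2<\rho$, and if the trajectory stays in $\mathcal D$ on
$[X_{\rho_2},X]\subset[X_{\rho_2},X_\rho]$, then
\begin{equation}\label{eq:K0}
 K_0\big|_X\le K_0\big|_{X_{\rho_2}}+\frac C{\rho_2}
 +C\big(f\rho+s_0\log^2\rho\big),
\end{equation}
where $C$ does not depend on $\rho_2$. We fix $\rho_2$ such that
$C/\rho_2\le\nu/2$.

\emph{Up to $X_\rho$.} On the fixed interval $[-1,X_{\rho_2}]$,
$(I,\delta)$ converges uniformly to $(I_*,\delta_*)$ as $\rho\to\infty$,
by \eqref{eq:pert} and $f\to0$. Then for large $\rho$, the right hand
side of \eqref{eq:K0} is less than $\nu$, and the trajectory cannot
reach the boundary of $\mathcal D$. Thus $|I-I_*|\le1$ on $[-1,X_\rho]$.

\emph{After $X_\rho$.} As long as $I\le2\rho$, we have
$|\dot I|\le C\rho^{\si-1}$, so $I$ varies by $\O(1)$ on
$[X_\rho,X_\rho+\rho^{1-\si}]$. Beyond this interval, $w_0$ does not
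depend on $\theta$, so $\d_\delta H_f=0$. By \eqref{eq:pert} and
\eqref{eq:param}, $|\dot I|\le C\rho^{1/2}\log\rho$ there. Hence
$I=\rho+o(\rho)$ on $[X_\rho,1]$.
\end{proof}

\subsection{Reaction of the background}
We now solve the coupled problem. The fast wave changes the phase of $w$
substantially, but it passes too quickly to change its modulus much.

\begin{lem}\label{lem:high}
For $\rho$ large enough, there exist smooth incoming data, compactly
supported in $0<s<s_0$, with $|a^{\rm in}|,|c^{\rm in}|\le\e$, such that
the solution of \eqref{eq:goursat} exists on $[0,s_0]$, and
\begin{equation}\label{eq:high}
 \int_0^{s_0}\inf_{X_\rho\le X\le1}\av{|a(s,X)|^{2\si-2}}_zds\ge8R^2.
\end{equation}
\end{lem}
\begin{proof}
Take first $a^{\rm in}=\e\mathbf 1_Z(z)$ and $c^{\rm in}=\e$. Consider
an interval $[0,s_1]\subset[0,s_0]$ on which the solution exists,
satisfies \eqref{eq:close}, and $|w|\le1+\sup|w_{\mid s=0}|$. Recall
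that the condition $m_1=m_1^0$ always holds. By Lemma~\ref{lem:lock},
$I\le2\rho$, so
\[
 \av{P_l}_z\le C(1+f\rho^{\si-1})\le C/s_0
 \quad\text{for }1\le l\le\si-1.
\]
The term $l=\si$ in the equation for $w$ is a real potential independent
of $x$, and does not affect the $H^3$ norm. The tame product estimate
yields
\[
 \frac d{ds}\|w\|_{H^3}\le\frac C{s_0}\|w\|_{H^3},
 \quad\text{hence}\quad\|w\|_{H^3}\le C\ \text{ on }[0,s_1].
\]
Since $\d_s|w|^2=-2\operatorname{Im}(\bar w\,\d_x^2w)$, we infer that
$|w|^2$ and the moments differ from their values at $s=0$ by at most
$Cs_0$. For large $\rho$, this improves our assumptions. By continuity
and the first point of Lemma~\ref{lem:goursat}, we may take $s_1=s_0$.

By Lemma~\ref{lem:lock}, the left hand side of \eqref{eq:high} is then
at least $s_0f(\rho/2)^{\si-1}=16R^2$. Finally, with $\rho$ fixed, we
approximate the incoming data in $L^1$ by smooth compactly supported
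data bounded by $\e$, and use the second point of
Lemma~\ref{lem:goursat}.
\end{proof}

Before the wave meets the modulated region, nothing happens, whatever
the incoming data.

\begin{lem}\label{lem:before}
For $\rho$ large enough and all incoming data with
$|a^{\rm in}|,|c^{\rm in}|\le\e$, the solution of \eqref{eq:goursat} in
the region $-1\le X\le T$ exists on $[0,s_0]$, and
\[
 |a|,|c|\le2\e\quad;\quad\|w-S(s+X)v_0\|_{H^3}\le Cs_0.
\]
\end{lem}
\begin{proof}
In this region, $w_0=v_0$. Assume that
$\|w-S(s+X)v_0\|_{H^3}\le\sqrt{s_0}$ for $s\le s_1$. The moments are
then independent of $\theta$ up to $\O(\sqrt{s_0})$. So as long as
$|a|,|c|\le2\e$, we have $\d_\delta W=\O(\sqrt{s_0})$, that is,
$\d_X|a|^2$ and $\d_X|c|^2$ are $\O(\sqrt{s_0})$. For small $s_0$, the
bound $|a|,|c|\le2\e$ therefore holds on the whole of $[-1,T]$. The
coefficients $\av{P_l}_z$ are then bounded, and Duhamel's formula gives
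$\|w-S(s+X)v_0\|_{H^3}\le Cs_0$. We conclude by continuity.
\end{proof}

\subsection{End of the proof of Proposition~\ref{prop:step}}
We take $G$ as in Lemma~\ref{lem:ref}, and
\[
 \Lambda'=1+\sup\big\{\|S(t)(v_\chi+b)\|_{L^\infty}\ ;\
 0\le\chi\le1,\ |b|\le2,\ 0\le t\le1\big\}.
\]
Given $R$, let $(a^{\rm in},c^{\rm in})$ be given by
Lemma~\ref{lem:high}. For $\chi\in[0,1]$, let $U_\chi$ be the solution
of \eqref{eq:limit} associated with the incoming data
$\chi(a^{\rm in},c^{\rm in})$, and let $(w^\chi,a^\chi,c^\chi)$ be its
components. By Lemmas~\ref{lem:goursat} and~\ref{lem:before}, $U_\chi$
is defined for $0\le t\le T$, and is smooth in all the variables,
including $\chi$. By Lemma~\ref{lem:high}, $U_1$ extends to $0\le t\le1$.
For $\chi=0$, we have $w^0=S(t)w_0$ and $a^0=c^0=0$.

By Lemma~\ref{lem:before} and the Lipschitz continuity of $S$ on bounded
subsets of $H^3$, $\|w^\chi-S(t)w_0\|_{H^3}\le Cs_0$ for $t\le T$. In
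view of \eqref{eq:M}, we can fix $\rho$ so large that $s_0\le\tau/2$
and, for $0\le t\le T$,
\begin{equation}\label{eq:small}
 \tn{w^\chi-S(t)w_0}\le\e\quad;\quad|a^\chi|,|c^\chi|\le2\e.
\end{equation}
The profiles are now fixed. We set $v'_\chi=U_\chi^{[\lambda]}(0)$. This
is a path, and we check (1)--(5) for large $\lambda$, using
Proposition~\ref{prop:wkb}.

(1) For $|b|\le1$, the triple $(S(t)(w_0+b),0,0)$ solves
\eqref{eq:w}--\eqref{eq:ac} on $[0,1]$, and corresponds to the initial
value $v'_0+b$. Hence $\Lambda(v')\le\Lambda'-1+o(1)$. The second point
of Proposition~\ref{prop:wkb}, applied to $U_\chi(0)-U_0(0)$ and to
$U_0(0)-v_0$, yields
\[
 d(v')\le9\e+o(1)\quad;\quad\|v'_0-v_0\|_M\le d(v)+\e+o(1).
\]

(2) Each function $w_0(X,\theta)$ is of the form $v_\chi+b$ with
$|b|\le\e$. By \eqref{eq:small},
$B_0(v',T')\le B_\e(v,T')+9\e+o(1)$, uniformly in $T'\le T$.

(3) For $|x|\le R$ and large $\lambda$, the point $X=X_0+x/(2N)$ belongs
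to $L_3$. In particular $X>T$, so $U_1^{[\lambda]}(t,x)=S(t)v_1(x)$ for
$t\le T$. On the other hand, $S(t)v'_1-U_1^{[\lambda]}(t)$ goes to zero
uniformly on $[0,1]\times\R$.

(4) By this uniform convergence, we may replace $S(t)v'_1$ with
$U_1^{[\lambda]}$ in (4) and (5). We apply the last point of
Proposition~\ref{prop:wkb} to $F=|U_1|^{2\si-2}$. Since $a=a^1$ is a
Fourier coefficient of $U_1$ in $(\alpha,\beta,\gamma)$, we have
$\av F_{\alpha,\beta,\gamma}\ge|a|^{2\si-2}$. If $T+3\tau\le t\le1$ and
$0\le s\le s_0$, then $X=t-s$ belongs to $[X_\rho,1]$. So by
\eqref{eq:high},
\[
 \av{F(t)}_{\mathcal T}\ge\frac{8R^2}{2\pi}>R.
\]

(5) The interval $E$ contains one of the finitely many intervals
$E_j=[\frac j{2R},\frac{j+1}{2R}]$, $j\in\Z$, included in $[-R,R]$. We
have $X_0\in[X_\rho,1]$ and $[X_0,X_0+s_0]\subset[T,T+3\tau]$. By
\eqref{eq:high},
\[
 \lim_{\lambda\to\infty}\int_T^{T+3\tau}\!\!\int_{E_j}F^{[\lambda]}dx\,dt
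 \ge\frac1{2R}\int_0^{s_0}\av{|a(s,X_0)|^{2\si-2}}_zds\ge4R.
\]
Proposition~\ref{prop:step} is proved, and with it
Theorem~\ref{theo:main}. \qed

\section{Remaining questions}\label{sec:open}

Theorem~\ref{theo:main} and \cite{Klaus} decide global well-posedness in
$M^{\infty,1}(\R)$ for all the defocusing odd powers but one. Is the
quintic equation globally well-posed in this space? For $\si=2$, our
argument fails twice. The growth of $I$ in \eqref{eq:red} is only
exponential, and the moment $m_{\si-1}$ which starts the next step is the
mean mass, which is conserved.

How smooth can the data be? At each step, $\lambda$ is chosen last, with
no quantitative control. So we obtain no regularity beyond
$u_0\in M^{\infty,1}$, and the theorem says nothing about smooth bounded
data.

Can blow-up occur for quasi-periodic data, or for data with summable
Fourier coefficients as in \cite{OhAP}? The slow modulations that we use
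cost almost nothing in $M^{\infty,1}$, but we do not control their
Fourier coefficients in $\ell^1$.

\end{document}
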